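\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\bF}{\mathbf F}
\newcommand{\bh}{\mathbf h}
\newcommand{\ff}{\mathbf f}

\title{Nonlinear Stability of Planar Viscous Shock Waves for Lions--Feireisl's Weak Solutions to the 3D Barotropic Compressible Navier--Stokes Equations with Large Initial Energy}
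\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large time behavior of Lions--Feireisl's finite energy weak solutions to the barotropic compressible Navier--Stokes equations in $\R\times\T^2$, when the far-field states are joined by a shock, by two shocks, or by a shock and a rarefaction wave. For $\gamma>3/2$, it is proved that every such solution converges to the planar viscous wave pattern, up to time-dependent shifts, provided that the shock strengths are at most $c_0(1+E_0)^{-N}$. Here the initial relative energy $E_0$ is arbitrary, the density may vanish and may be unbounded, and the rarefaction wave need not be weak. The proof adds to the relative energy a corrector built from a renormalized pressure difference. It shows that the distance from the weak solution to a smooth planar flow is controlled by the dissipation. The weighted estimate needed at the shock is then carried out on an averaged flow, so that no local energy inequality is required.
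\end{abstract}

\section{Introduction and main results}

We consider the motion of a viscous barotropic gas in $\Omega=\R\times\T^2$, $\T=\R/\mathbb Z$, governed by
\begin{equation}\label{ns}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P(\rho)=\cL u:=\mu\Delta u+(\mu+\lambda)\nabla\dv u .
\end{cases}
\end{equation}
The unknowns are the density $\rho\ge0$ and the velocity $u=(u_1,u_2,u_3)$. The pressure and the constant viscosities satisfy
\[
P(\rho)=\rho^\gamma,\quad \gamma>\tfrac32,\qquad \mu>0,\quad 2\mu+3\lambda\ge0,
\]
and we put $\nu=2\mu+\lambda$. The initial and far-field conditions are
\begin{equation}\label{data}
(\rho,\rho u)|_{t=0}=(\rho_0,m_0),\qquad (\rho,u)\to(\rho_\pm,v_\pm e_1)\quad\text{as }x_1\to\pm\infty,
\end{equation}
where $\rho_\pm>0$. One expects the solution to approach the viscous version of the Riemann solution of the Euler equations with end states $U_\pm=(\rho_\pm,v_\pm)$.

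In one dimension this has been studied for a long time. The stability of viscous shocks under small perturbations goes back to Matsumura--Nishihara \cite{MN85} and, for systems with artificial viscosity, to Goodman \cite{Go}. The superposition of a shock and a rarefaction wave was posed as an open problem in \cite{MN92}. It was treated for weak waves and small perturbations by Kang--Vasseur--Wang \cite{KVW}, using the method of $a$-contraction with shifts of Kang--Vasseur \cite{KV}; see \cite{HKK} for two shocks. Very recently, Zhang--Zhao \cite{ZZ} allowed large $H^1$ perturbations away from vacuum. Their proof passes through uniform upper and lower bounds for the specific volume.

In three dimensions, Wang--Wang \cite{WW} proved the stability of a weak planar shock in $\R\times\T^2$ under small $H^2$ perturbations. For periodic perturbations, composite weak waves, the outflow problem and heat-conducting gases in $\R^3$, see \cite{Yu}, \cite{Me}, \cite{KKL} and \cite{HX}, respectively. Chen--Cheng--Vasseur--Wang \cite{CCVW} work with weak solutions in two dimensions, but their result concerns the inviscid limit and density-dependent viscosities. For general large data, the only global solutions of \eqref{ns} available are the weak solutions of Lions \cite{L} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. In bounded domains, Fang--Zi--Zhang \cite{FZZ} proved their exponential decay assuming an upper bound on the density, and Peng--Shi--Wu \cite{PSW} removed that assumption. Kang--Peng--Xiong \cite{KPX} then treated the non-constant equilibria created by large potential forces; see also \cite{SX}, and \cite{FLS} for thermally driven flows. However, to our knowledge, it has remained open whether a planar viscous shock for \eqref{ns} attracts solutions with large initial energy, and even whether it attracts Lions--Feireisl's weak solutions with small energy. We prove both, for shocks that are weak in terms of the energy.

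We first describe the wave pattern. For functions of $(t,x_1)$, the subscript $x$ stands for $\partial_1$. We assume that the Riemann solution has no vacuum. It then consists of a $1$-wave from $U_-$ to a state $U_m=(\rho_m,v_m)$ and a $2$-wave from $U_m$ to $U_+$. Each is a Lax shock or a rarefaction wave, and a trivial wave counts as a rarefaction wave. Fix $\Lambda>1$ such that
\begin{equation}\label{Lam}
\Lambda^{-1}\le\rho_-,\rho_m,\rho_+\le\Lambda,\qquad |v_-|,|v_m|,|v_+|\le\Lambda .
\end{equation}
Let $\cS\subset\{1,2\}$ be the set of shocks. Throughout, $\cS\neq\emptyset$. For $i\in\cS$, let $\sigma_i$ be the shock speed, let $v_i^->v_i^+$ be the velocities on its left and right, and set
\[
\ep_i=v_i^--v_i^+,\qquad \ep=\max_{i\in\cS}\ep_i .
\]
Given a shift $X_i(t)$, we denote by $(r_i,v_i)(t,x_1)$ the viscous shock profile of Lemma \ref{shock}, evaluated at $x_1-\sigma_it-X_i(t)$. For $i\notin\cS$, $(r_i,v_i)$ is the smooth rarefaction wave of Lemma \ref{rare}, which differs from the centered one by $O(t^{-1/2})$ uniformly in $x_1$. The wave pattern is
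\begin{equation}\label{pattern}
(r,v)=(r_1,v_1)+(r_2,v_2)-U_m .
\end{equation}

Next, we introduce the weak solutions. Set
\[
H(\rho)=\frac{\rho^\gamma}{\gamma-1},\qquad G(\rho,r)=H(\rho)-H(r)-H'(r)(\rho-r).
\]
Fix smooth monotone functions $\bar r,\bar v$ of $x_1$ with $(\bar r,\bar v)=U_\pm$ for $\pm x_1\ge1$. A \emph{comparison flow} is a pair $(r,V)(t,x_1)\in(0,\infty)\times\R^3$ such that $(r-\bar r,V-\bar ve_1)$ is $C^1$ in time with values in $H^3(\R)$. Its residuals are
\begin{equation}\label{res}
F_1=r_t+(rV_1)_x,\qquad F_2=V_t+V_1V_x+r^{-1}(\nabla P(r)-\cL V).
\end{equation}
With $w=u-V$, we write
\[
\eta=\tfrac12\rho|w|^2+G(\rho,r),\qquad E=\int_\Omega\eta\,dx,\qquad D=\int_\Omega\big(\mu|\nabla w|^2+(\mu+\lambda)(\dv w)^2\big)dx .
\]
The relative energy inequality reads
\begin{equation}\label{rei}
\begin{aligned}
E(t)+\int_s^tD\le E(s)-\int_s^t\!\!\int_\Omega\Big(&\rho w_1\,w\cdot V_x+(\gamma-1)G(\rho,r)\,\partial_1V_1+\frac{\rho-r}{r}\,w\cdot\cL V\\
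&+H''(r)(\rho-r)F_1+\rho w\cdot F_2\Big).
\end{aligned}
\end{equation}

\begin{definition}[Finite energy weak solutions, cf.\ \cite{L,FNP}]\label{def}
We call $(\rho,u)$ a finite energy weak solution of \eqref{ns}--\eqref{data} if the following holds, with $(r,V)=(\bar r,\bar ve_1)$.

$\bullet$ $\rho\ge0$, and $E\in L^\infty(0,T)$, $w\in L^2(0,T;H^1(\Omega))$ for every $T>0$.

$\bullet$ $\rho\in C([0,\infty);L^1_{\rm loc})$ and $\rho u\in C_{\rm weak}([0,\infty);L^{2\gamma/(\gamma+1)}_{\rm loc})$ take the initial values in \eqref{data}, and \eqref{ns} holds in distributions.

$\bullet$ For every $\beta\in C^1([0,\infty))$ that is constant near infinity,
\[
\beta(\rho)_t+\dv(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\dv u=0\quad\text{in distributions.}
\]

$\bullet$ The inequality \eqref{rei} holds for $s=0$ and almost every $t>0$.

\noindent If \eqref{rei} also holds for almost every $s>0$ and almost every $t>s$, we say that the strong energy inequality holds.
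\end{definition}

The densities $\eta$ of two comparison flows differ by an affine function of $(\rho,\rho u)$, whose coefficients are admissible test functions for \eqref{ns}. Hence, by the usual computation \cite{FJN}, \eqref{rei} holds for all comparison flows as soon as it holds for one. We measure the data by
\[
E_0=\sum_\pm\int_{\{\pm x_1>0\}}\Big(\frac{|m_0-\rho_0v_\pm e_1|^2}{2\rho_0}+G(\rho_0,\rho_\pm)\Big)dx,
\]
where $\rho_0\ge0$, and $m_0=0$ on $\{\rho_0=0\}$. The following consequence of the Lions--Feireisl theory is proved in Section 4.

\begin{lemma}\label{exist}
If $E_0<\infty$, then \eqref{ns}--\eqref{data} has a finite energy weak solution.
\end{lemma}

For $z\in\R$, let $\Omega_z=(z,z+1)\times\T^2$, and let
\[
E_{\rm loc}(t)=\sup_{z\in\R}\int_{\Omega_z}\eta\,dx .
\]
Our main result is the following.

\begin{theorem}\label{main}
There are positive constants $c_0,C_0,N$, depending only on $\gamma,\mu,\lambda,\Lambda$, with the following property. Assume \eqref{Lam}, $E_0<\infty$ and
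\begin{equation}\label{small}
\ep\le c_0(1+E_0)^{-N}.
\end{equation}
Then for every finite energy weak solution of \eqref{ns}--\eqref{data} there are shifts $X_i\in C^1([0,\infty))$, $i\in\cS$, with $X_i(0)=0$, such that, relative to the wave pattern $(r,ve_1)$ in \eqref{pattern},
\begin{gather}
\operatorname*{ess\,sup}_{t>0}E(t)+\int_0^\infty\Big(D+\sum_{i\in\cS}\ep_i|\dot X_i|^2\Big)dt\le C_0(1+E_0),\label{m1}\\
\int_0^\infty E_{\rm loc}(t)^2\,dt\le C_0(1+E_0)^N,\label{m2}
\end{gather}
and, for every $1\le p<\gamma$,
\begin{equation}\label{m3}
\lim_{t\to\infty}\Big(\sup_z\|(\rho-r)(t)\|_{L^p(\Omega_z)}+\sup_z\int_t^{t+1}\|u-ve_1\|^2_{H^1(\Omega_z)}ds+\sum_{i\in\cS}|\dot X_i(t)|\Big)=0 .
\end{equation}
If the strong energy inequality holds, then also $\operatorname*{ess\,lim}_{t\to\infty}E_{\rm loc}(t)=0$.
\end{theorem}

\begin{remark}
Only the energy of the data enters \eqref{small}. A shock of strength $\ep$ attracts all perturbations with $1+E_0\le(c_0/\ep)^{1/N}$, and this bound tends to infinity as $\ep\to0$. The data may contain vacuum regions, unbounded density and large non-planar motions. No zero mass condition is imposed. Since $\Lambda$ is arbitrary, the rarefaction wave may be strong. In the case of two shocks, the strengths need not be comparable.
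\end{remark}

\begin{remark}
The threshold in \eqref{small} depends on $E_0$. We do not prove that one fixed shock attracts data of every energy, and we do not treat strong shocks or jumps of the tangential velocity. Also, we do not claim that the solutions constructed in Lemma \ref{exist} satisfy the strong energy inequality. It is used only for the last sentence of Theorem \ref{main}.
\end{remark}

Let us comment on the proof. The shift and the weighted Poincar\'e inequality that we use at the shock are those of \cite{KV,KVW}. In those works the relative energy is also multiplied by a non-constant weight, which controls the waves crossing the shock, an idea already present in \cite{Go}. This step is not available for weak solutions. They are not known to satisfy a local energy inequality, and for $\gamma<3$ the fluxes $\rho|u|^2u$ and $\rho^\gamma u$ are not even known to be locally integrable. The effective velocity used in \cite{KV,KVW,WW} is not available either, since it contains $\nabla\rho$.

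We use instead the idea of Kang--Peng--Xiong \cite{KPX}, which develops that of \cite{PSW}. They test the momentum equation with an inverse divergence of a renormalized difference between $\rho$ and a non-constant background. This produces a dissipation for the density at the level of the energy. In the infinite cylinder, the whole potential energy cannot be dissipated in this way. We take
\[
\Phi=\nabla(L^{-2}-\Delta)^{-1}\arctan\big(P(\rho)-P(r)\big),\qquad L\gg 1+E_0 .
\]
The pressure term is then a nonnegative double integral that measures the oscillation of the pressure below the scale $L$. (Double integrals of a related kind are used for compactness in \cite{BJ}.) A commutator identity shows that the remaining terms are controlled by the dissipation. Hence the weak solution is close, in relative energy, to a smooth planar flow of small amplitude.

Next we average the equations at the scale $L$, in the spirit of \cite{CET}. The averages solve the one-dimensional Euler equations up to a stress whose square is controlled by the dissipation. They are smooth, so their energy can be weighted. All this loses powers of $L$. However, the weight is of size $\ep$, so every loss is multiplied by $\ep$ when it returns to the energy inequality. This is the origin of \eqref{small}.

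Section 2 collects preliminary lemmas. Theorem \ref{main} is proved in Section 3, and Section 4 discusses existence. The letters $C,c$ denote positive constants depending only on $\gamma,\mu,\lambda,\Lambda$. We write $\|\cdot\|_p$ for the $L^p$ norm and $\langle f\rangle=\int_{\T^2}f\,dx_2dx_3$. Integrals without a domain are over $\Omega$, or equivalently over $\R$ for planar functions.

\section{Preliminaries}

Let $\Psi(s)=\min\{s^2,|s|\}$, so that $\Psi(s+s')\le C(\Psi(s)+\Psi(s'))$. The first lemma follows by treating bounded and large values of $\rho$ separately.

\begin{lemma}\label{elem}
Let $r,r'\in[\frac1{4\Lambda},4\Lambda]$, $\rho\ge0$, $w,w'\in\R^3$ with $|w-w'|\le8\Lambda$. Put $G=G(\rho,r)$ and $\eta=\frac12\rho|w|^2+G$. Then
\begin{gather}
cG\le\Psi(P(\rho)-P(r))\le CG,\qquad 1+\rho^\gamma\le CG\quad\text{if }\rho<r/2\text{ or }\rho>8\Lambda,\label{e1}\\
|\rho-r|+|P(\rho)-P(r)|+\rho|w|\le C(\eta^{1/2}+\eta),\qquad |\rho-r||w|\le C\eta\quad\text{if }\rho\ge r/2,\label{e2}\\
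\tfrac12\rho|w'|^2+G(\rho,r')\le C\big(\eta+|w-w'|^2+|r-r'|^2\big).\label{e3}
\end{gather}
\end{lemma}

The next lemma controls the velocity near vacuum.

\begin{lemma}\label{vac}
Let $r$ take values in $[\frac1{4\Lambda},4\Lambda]$, and let $w\in H^1(\Omega)$ and $E<\infty$. Then $\|w\|_2^2\le CE+C(1+E)^2D$, and for every $f=f(x_1)\ge0$,
\begin{equation}\label{vac1}
\int f|\rho-r||w|\le C\|f\|_\infty E+C(\|f\|_1+\|f\|_2)(1+E)^{1/2}D^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The set $\mathcal V=\{\rho<r/2\}$ has measure at most $CE$, and $\|w-\langle w\rangle\|_2^2\le CD$. Let $J$ be any interval of length $1+E+2|\mathcal V|$. Integration over $(J\times\T^2)\setminus\mathcal V$ gives $|J|\inf_J|\langle w\rangle|^2\le C(E+D)$. Hence
\[
\|\langle w\rangle\|_\infty\le C+C(1+E)^{1/2}D^{1/2}.
\]
On $\mathcal V$, write $w=\langle w\rangle+(w-\langle w\rangle)$. Outside $\mathcal V$, use $|w|^2\le C\eta$ and \eqref{e2}. Both claims follow.
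\end{proof}

We now turn to the waves. Put
\[
c_m=\sqrt{P'(\rho_m)},\qquad k_m=\frac{\gamma+1}2\rho_m,\qquad \kappa_1=1,\quad\kappa_2=-1,\qquad \zeta_i=|\partial_1v_i|,\quad\zeta=\zeta_1+\zeta_2 .
\]
The following facts on weak shock profiles are classical; see \cite{MN85,KVW}.

\begin{lemma}\label{shock}
Let $i\in\cS$ and $\ep_i\le c$. There is a smooth traveling wave $(r_i,v_ie_1)(\xi)$, $\xi=x_1-\sigma_it$, of \eqref{ns} joining the two states of the shock. The function $y_i=(v_i^--v_i)/\ep_i$ increases from $0$ to $1$, we normalize it by $y_i(0)=\frac12$, and
\begin{gather}
\nu\zeta_i=k_m(1+O(\ep_i))\,\ep_i^2\,y_i(1-y_i),\qquad \zeta_i\le C\ep_i^2e^{-c\ep_i|\xi|},\qquad|\zeta_i'|\le C\ep_i\zeta_i,\label{s1}\\
v_i-\sigma_i=\kappa_ic_m+O(\ep_i),\qquad r_i'=\Big(\frac{\kappa_i\rho_m}{c_m}+O(\ep_i)\Big)\zeta_i .\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
The profile equations are $r_i(v_i-\sigma_i)=j$, with $j$ constant, and $\nu v_i'=f(v_i)$, where $f(v)=jv+P(j/(v-\sigma_i))-{\rm const}$. The Rankine--Hugoniot conditions give $f(v_i^\pm)=0$ and the first relation in \eqref{s2}. The second follows by differentiating $r_i(v_i-\sigma_i)=j$. On $[v_i^+,v_i^-]$ we have
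\[
f''=(\gamma+1)\frac{rP'(r)}{(v-\sigma_i)^2}=2k_m+O(\ep_i),\qquad r=\frac j{v-\sigma_i}.
\]
Thus $f(v)=(k_m+O(\ep_i))(v-v_i^-)(v-v_i^+)$ and $|f'|\le C\ep_i$. This gives the existence of the profile and \eqref{s1}.
\end{proof}

\begin{lemma}\label{rare}
Let $i\notin\cS$ and $T=1+t$. There is a smooth function $(r_i,v_i)(t,x_1)$, with values on the rarefaction curve between the two states, such that
\[
0\le\partial_1v_i\le CT^{-1},\qquad|\partial_1r_i|\le C\zeta_i .
\]
It differs by at most $CT^{-1/2}$ from the centered wave at time $T$, and coincides with it outside the set $J_i(t)$ of points within distance $T^{1/2}$ of the two edges of the fan. Moreover, $\partial_1^2v_i$ and the residuals \eqref{res} of $(r_i,v_ie_1)$ are bounded by $CT^{-3/2}\mathbf 1_{J_i(t)}$.
\end{lemma}

\begin{proof}
Parametrize the rarefaction curve by the characteristic speed $\ell\in[\ell^-,\ell^+]$, so that $dv/d\ell=2/(\gamma+1)$. Take a smooth convex $\Theta$ with $\Theta(s)=\max\{s,0\}$ for $|s|\ge1$. Let $(r_i,v_i)$ be the state with speed
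\[
\ell=\ell^-+T^{-1/2}\big(\Theta(s^-)-\Theta(s^+)\big),\qquad s^\pm=T^{-1/2}(x_1-\ell^\pm T).
\]
Then $0\le\ell_x\le T^{-1}$ and $|\ell_{xx}|\le CT^{-3/2}\mathbf 1_{J_i}$. The residuals in the Euler equations are bounded multiples of $\ell_t+\ell\ell_x$. We have
\[
\Big(\partial_t+\frac{x_1}T\partial_1\Big)\big(T^{-1/2}\Theta(s^\pm)\big)=\tfrac12T^{-3/2}\big(s^\pm\Theta'(s^\pm)-\Theta(s^\pm)\big),
\]
which vanishes for $|s^\pm|\ge1$. Also $|\ell-x_1/T|\,\ell_x\le CT^{-3/2}\mathbf 1_{J_i}$. The lemma follows.
\end{proof}

To describe the interaction of the two waves, let $\cI_1=(-\infty,v_mt)$, $\cI_2=(v_mt,\infty)$, $d_i=|(r_i,v_i)-U_m|$, and
\begin{gather*}
\fe=\zeta_1d_2+\zeta_2d_1+\sum_{i=1}^2\zeta_i\mathbf 1_{\R\setminus\cI_i}+\sum_{i\notin\cS}(1+t)^{-3/2}\mathbf 1_{J_i(t)},\\
\alpha(t)=(1+t)^{-5/4}+\sum_{i\in\cS}\ep_ie^{-c\ep_it}.
\end{gather*}
Note that $\int_0^\infty\alpha\,dt\le C$. Since one of the waves is a weak shock, the density in \eqref{pattern} satisfies $r\in[\frac1{2\Lambda},2\Lambda]$ for $\ep\le c$. For this pattern $F_2$ is parallel to $e_1$, and we regard it as a scalar.

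\begin{lemma}\label{inter}
Assume that $\ep\le c$, $X_i(0)=0$ and $|\dot X_i|\le c_m/4$. Then
\begin{gather}
\Big|F_1+\sum_{i\in\cS}\dot X_i\partial_1r_i\Big|+\Big|F_2+\sum_{i\in\cS}\dot X_i\partial_1v_i\Big|\le C\fe,\qquad|v_{xx}|\le C(\ep\zeta+\fe),\label{i1}\\
\|\fe\|_2+\|\fe\|_\infty+\|\fe\|_1^2\le C\alpha,\qquad\|v_x\|_{W^{1,\infty}}^2\le C(\ep+\alpha).\label{i2}
\end{gather}
\end{lemma}

\begin{proof}
To get \eqref{i1}, subtract the equations of the two waves from \eqref{res} and use $|(r,v)-(r_i,v_i)|=d_{3-i}$. The center of the $i$-th shock lies on the $\cI_i$ side of $v_mt$, at distance at least $c_mt/2$. Hence the $L^\infty$ norm of $d_i$ and the $L^1\cap L^\infty$ norm of $\zeta_i$ over $\R\setminus\cI_i$ are at most $C\ep_ie^{-c\ep_it}$. For a rarefaction wave they vanish when $t\ge C$. Over $\R$, all these norms are bounded. So the first three terms of $\fe$ are $O(\alpha)$ in $L^1\cap L^\infty$. Since $|J_i(t)|\le4(1+t)^{1/2}$, we obtain \eqref{i2}.
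\end{proof}

The following inequality is \cite[Lemma 2.9]{KV} when $J=(0,1)$. The general case follows by rescaling, because $(y-y_-)(y_+-y)\le y(1-y)$ on $J=(y_-,y_+)$.

\begin{lemma}[\cite{KV}]\label{poin}
For every interval $J\subset(0,1)$ and every $f\in L^2(J)\cap H^1_{\rm loc}(J)$,
\[
\int_Jf^2dy\le\frac1{|J|}\Big(\int_Jf\,dy\Big)^2+\frac12\int_Jy(1-y)|f'|^2dy .
\]
\end{lemma}

Finally, we record the properties of the operator that takes the place of the Bogovskii operator.

\begin{lemma}\label{op}
For $L\ge1$, the operator $\cA=(L^{-2}-\Delta)^{-1}$ on $\Omega$ is the convolution with an even kernel $k>0$, such that $\int k=L^2$ and $k\ge c/L$ for $|x_1|\le2L$. For $1<p<\infty$,
\[
\|\cA f\|_{W^{2,p}}\le C(p)L^2\|f\|_p,\qquad\|\nabla\cA f\|_\infty\le CL\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
The kernel is the periodization in $(x_2,x_3)$ of $e^{-|x|/L}/(4\pi|x|)$. Thus $\|\nabla k\|_1\le CL$, $\|\cA f\|_p\le L^2\|f\|_p$ and $\|\Delta\cA f\|_p\le2\|f\|_p$. Sum the interior Calder\'on--Zygmund estimates over unit cells.
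\end{proof}

\section{Proof of Theorem \ref{main}}

From now on, $w,\eta,E,D$ are taken relative to the wave pattern \eqref{pattern}. Let $K$ be a large number, and set
\[
L=K^2,\qquad\delta=K^{-1/2}.
\]
The constants $C,c$ never depend on $K$. We write $A\lesssim B$ if $A\le K^CB$. We shall work on an interval $[0,t_*]$ on which the shifts are $C^1$ and
\begin{equation}\label{boot}
E(t)\le K\ \text{ a.e.},\qquad X_i(0)=0,\qquad|\dot X_i(t)|\le\delta .
\end{equation}

First, we define
\[
\Pi=P(\rho)-P(r),\qquad b=\arctan\Pi,\qquad\Phi=\nabla\cA b .
\]
By \eqref{e1}, $\Pi\in L^2+L^1$ and $b\in L^2\cap L^\infty$, with norms $\lesssim1$. Since $-\dv\Phi=b-L^{-2}k*b$, we have
\begin{equation}\label{O}
\cO:=-\int\Pi\dv\Phi=\frac1{2L^2}\iint k(x-x')\big(\Pi(x)-\Pi(x')\big)\big(b(x)-b(x')\big)dx\,dx',
\end{equation}
and $0\le\cO\lesssim1$. With $\eta_1=\frac12\rho w_1^2+G(\rho,r)$, the dissipation functionals are
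\[
\cN_0=D+\int\zeta\eta_1+\sum_{i\in\cS}\ep_i|\dot X_i|^2,\qquad\cN=\cN_0+\cO .
\]
We also need
\begin{gather*}
B_i=\int\zeta_i\big(\rho w_1^2+(\gamma-1)G(\rho,r)\big),\qquad Y_i=\int\big(\rho w_1\partial_1v_i+H''(r)(\rho-r)\partial_1r_i\big),\\
D_i=\nu\int_{\cI_i}|\partial_1\langle w_1\rangle|^2dx_1 .
\end{gather*}
Since $\mu+\lambda>0$ and $\langle\dv w\rangle=\partial_1\langle w_1\rangle$, Jensen's inequality gives $D_1+D_2\le D$.

Next, fix an even function $0\le\omega_1\in C_c^\infty(-1,1)$ of integral one. Let $\omega=L^{-1}\omega_1(\cdot/L)$ and $[f]=\omega*\langle f\rangle$. We define a smooth planar flow $(\hat\rho,\hat u)$ by
\[
\hat\Pi=[\Pi],\qquad P(\hat\rho)=P(r)+\hat\Pi,\qquad\hat w=\frac{[\rho w]}{[\rho]},\qquad\hat u=ve_1+\hat w,
\]
and we set
\[
\tilde w=w-\hat w=u-\hat u,\qquad\hat\eta=\tfrac12\rho|\tilde w|^2+G(\rho,\hat\rho),\qquad a=|\hat\Pi|+|\hat w_1| .
\]

The theorem rests on three propositions, whose proofs are postponed. In each of them we assume \eqref{boot}, $K\ge K_0$ and $\ep\le K^{-N_0}$, where $K_0$ and $N_0$ are large constants depending only on $\gamma,\mu,\lambda,\Lambda$.

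\begin{pro}\label{P1}
For almost every $t\le t_*$, the planar flow is well defined, $\hat\rho\in[\frac1{4\Lambda},4\Lambda]$, and
\begin{gather}
\|(\hat\Pi,\hat w)\|_\infty\le C\delta\le1,\qquad\|(\hat\Pi,\hat w)\|_2^2+\int\hat\eta\le CE,\label{p1}\\
\|\tilde w\|_{H^1}^2+\|\hat w_x\|_{H^2}^2\lesssim D,\qquad\int G(\rho,\hat\rho)+\|\hat\Pi_x\|_{H^1}^2\lesssim\cO,\label{p2}\\
w_1^2+|\rho-r||w_1|\le C(\eta_1+|\tilde w|^2),\qquad\int\hat\eta+\int\zeta a^2\lesssim\cN.\label{p3}
\end{gather}
\end{pro}

\begin{pro}\label{P2}
For $t\le t_*$, we have $\displaystyle\int_0^t\cO\lesssim1+\int_0^t\cN_0$.
\end{pro}

\begin{pro}\label{P3}
There is $C_1>0$, depending only on $\gamma,\mu,\lambda,\Lambda$, such that for $i\in\cS$ and $t\le t_*$,
\[
\int_0^tB_i\le\int_0^t\Big(\frac23D_i+\frac{C_1}{\ep_i}Y_i^2+C\alpha E\Big)+K^C\ep\Big(1+\int_0^t\cN\Big).
\]
\end{pro}

\noindent{\bf Proof of Theorem \ref{main}.}
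\emph{Step 1. The uniform bound.} Define the shifts by
\begin{equation}\label{ode}
\dot X_i=-\frac{2C_1}{\ep_i}Y_i,\qquad X_i(0)=0,\qquad i\in\cS .
\end{equation}
The integrand of $Y_i$ is affine in $(\rho,\rho u_1)$, with smooth exponentially localized coefficients. On bounded time intervals, $(\rho,\rho u)$ is weakly continuous and is bounded in $L^1(\Omega_z)$ uniformly in $z$. So the right-hand side of \eqref{ode} is continuous in $t$ and globally Lipschitz in the shifts. Hence \eqref{ode} has a global $C^1$ solution, and $(r,ve_1)$ is a comparison flow.

Let $\cM(t)$ be the right-hand side of \eqref{rei} with $s=0$, minus $\int_0^tD$. Then $\cM$ is continuous, $E\le\cM$ a.e., and $\cM(0)=E(0)\le C(1+E_0)$ by \eqref{e3}. Take $K=K_1(1+E_0)$ with $K_1\ge K_0$ large, so that $\cM(0)<K$. Let $t_*$ be any time such that $\cM\le K$ on $[0,t_*]$. By \eqref{e2} and \eqref{s1},
\[
|\dot X_i|\le\frac C{\ep_i}\int\zeta_i(\eta^{1/2}+\eta)\le C\big((\ep K)^{1/2}+\ep K\big)\le\delta
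\]
on $[0,t_*]$, if $N_0$ is large. Thus \eqref{boot} holds.

The velocity decreases across a shock and increases across a rarefaction wave. So \eqref{i1} and \eqref{ode} give
\[
\cM'=-D+\sum_{i\in\cS}\Big(B_i-\frac{2C_1}{\ep_i}Y_i^2\Big)-\sum_{i\notin\cS}B_i+\mathcal Q,
\]
where
\[
|\mathcal Q|\le C\int(\ep\zeta+\fe)|\rho-r||w_1|+C\int\fe(\eta^{1/2}+\eta)\le\frac18D+C\alpha(1+E)+K^C\ep\,\cN_0 .
\]
Here we used \eqref{p2} and \eqref{p3} for the term with $\ep\zeta$, and \eqref{vac1} and \eqref{i2} for the terms with $\fe$. The coefficient of $\alpha(1+E)$ does not depend on $K$.

We integrate in time, write $B_i=\frac98B_i-\frac18B_i$ for $i\in\cS$, and apply Proposition \ref{P3} to the first part. Since $\frac98\cdot\frac23+\frac18<1$, Proposition \ref{P2} then yields
\[
\cM(t)+c\int_0^t\cN_0\le C(1+E_0)+C\int_0^t\alpha\cM+K^C\ep\Big(1+\int_0^t\cN_0\Big).
\]
If $\ep\le K^{-N_1}$ with $N_1\ge N_0$ large, the last term is absorbed. By Gronwall's inequality,
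\[
\cM(t)+\int_0^t\cN_0\le C_2(1+E_0)\qquad(t\le t_*),
\]
with $C_2$ independent of $K$. Fix $K_1\ge2C_2$. By continuity, $\cM\le K/2$ for all times. The condition $\ep\le K^{-N_1}$ follows from \eqref{small} if $N\ge N_1$ and $c_0=K_1^{-N_1}$. We have proved \eqref{m1} and, by Proposition \ref{P2},
\begin{equation}\label{Nint}
\int_0^\infty\cN\,dt\lesssim1 .
\end{equation}

\emph{Step 2. Convergence.} By \eqref{p1}, \eqref{p2} and the inequality $\|f\|_\infty^2\le\|f\|_2\|f_x\|_2$ on $\R$,
\begin{equation}\label{agmon}
\|(\hat\Pi,\hat w)\|_\infty^4\lesssim\cN .
\end{equation}
By \eqref{e3}, $E_{\rm loc}\le C\int\hat\eta+C\|(\hat\Pi,\hat w)\|_\infty^2$. As $\int\hat\eta\lesssim\min\{1,\cN\}$, we get $E_{\rm loc}^2\lesssim\cN$. This proves \eqref{m2}, after enlarging $N$. The limit for the velocity in \eqref{m3} follows from $w=\hat w+\tilde w$, \eqref{p2}, \eqref{Nint} and \eqref{agmon}.

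Take $0\le\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[0,1]$, and let $m(t)=\sup_z\int\chi(x_1-z)b^2$. Then $m\le CE_{\rm loc}$. We use the equation $(b^2)_t+\dv(b^2u)=b^2\dv u+2bg$, where $g$ is given in \eqref{beq} below. Since $|u|+|\nabla u|+|g|\le C(1+|\tilde w|+|\nabla w|)$, it gives
\[
|m(t)-m(s)|\lesssim\int_s^t(1+D^{1/2}).
\]
So $m$ is uniformly continuous and square integrable, and $m(t)\to0$. Hence $\rho-r\to0$ in measure on $\Omega_z$, uniformly in $z$. As $\rho$ is bounded in $L^\gamma(\Omega_z)$, the limit for the density follows.

Similarly, we test \eqref{ns} with the coefficients of $(\rho,\rho u_1)$ in $Y_i$. The fluxes $\rho u$, $\rho u\otimes u$, $P(\rho)$ are bounded in $L^1(\Omega_z)$ uniformly in $t$ and $z$, so $|\dot Y_i|\lesssim1+D^{1/2}$. Thus $\dot X_i$ is uniformly continuous and square integrable, and $\dot X_i\to0$. This proves \eqref{m3}.

\emph{Step 3. The case of the strong energy inequality.} By \eqref{Nint}, we can choose $s_n\in(n,n+1)$ such that $\cN(s_n)\to0$, Proposition \ref{P1} holds at $s_n$, and \eqref{rei} holds with $s=s_n$. On $[s_n,s_n+2]$ we use the comparison flow
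\[
r^n(t)=r(t)+(\hat\rho-r)(s_n),\qquad V^n(t)=v(t)e_1+\hat w(s_n).
\]
Let $E^n$ be its relative energy. Then $E^n(s_n)=\int\hat\eta(s_n)\to0$.

By \eqref{p2} and \eqref{agmon}, the two added functions tend to zero in $L^\infty$, while their first derivatives and $\hat w_{xx}(s_n)$ tend to zero in $L^2\cap L^\infty$. In view of Lemma \ref{inter} and $\dot X_i\to0$, the residuals of $(r^n,V^n)$ tend to zero in $L^2\cap L^\infty$, and $V^n_x$, $V^n_{xx}$ stay bounded. On $\{\rho<r^n/2\}$, a set of measure at most $CE^n$, we use $|u-V^n|\le3+|\tilde w|^2$. Then \eqref{rei} and \eqref{e2} give
\[
E^n(t)\le o(1)+C\int_{s_n}^t\big(E^n+\|\tilde w\|_2^2\big).
\]
By \eqref{p2} and Gronwall's inequality, $E^n\to0$ in $L^\infty(s_n,s_n+2)$. Finally, $E_{\rm loc}\le CE^n+o(1)$ on this interval by \eqref{e3}. The theorem is proved. \qed

\medskip
It remains to establish the three propositions. We use the notation
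\[
\rho_*=\rho\mathbf 1_{\{\rho>8\Lambda\}},\qquad\gamma_0=\min\{\gamma,2\}.
\]

\noindent{\bf Proof of Proposition \ref{P1}.}
We have $[\eta]\le CK/L=C\delta^2$ and $\int[\eta]=E$. By \eqref{e2} and Jensen's inequality,
\begin{equation}\label{avg}
[|\rho-r|]+[|\Pi|]+[\rho|w|]\le C[\eta]^{1/2}\le C\delta .
\end{equation}
Thus $[\rho]$ and $\hat\rho$ lie in $[\frac1{4\Lambda},4\Lambda]$ for large $K$, and \eqref{p1} follows from \eqref{avg} and \eqref{e3}.

Let $Q_z=(z-L,z+L)\times\T^2$, and let $w_z$ be the mean of $w$ over $Q_z$. The Poincar\'e--Sobolev inequality gives $\|w-w_z\|_{L^6(Q_z)}\lesssim\|\nabla w\|_{L^2(Q_z)}$, and $\|\rho\|_{L^{6/5}(Q_z)}\lesssim1$. For fixed $z$, we differentiate the identity $\hat w-w_z=[\rho(w-w_z)]/[\rho]$ and evaluate at $x_1=z$. This gives
\begin{equation}\label{cell}
|\hat w(z)-w_z|+\sum_{j=1}^3|\partial_1^j\hat w(z)|\lesssim\|\nabla w\|_{L^2(Q_z)} .
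\end{equation}
Consequently $\|\tilde w\|_{L^2(Q_z)}\lesssim\|\nabla w\|_{L^2(Q_z)}+\|\hat w_x\|_{L^2(Q_z)}$. Squaring and integrating in $z$, we obtain the first estimate in \eqref{p2}.

For the pressure, note that
\[
(s-s')(\arctan s-\arctan s')\ge c\Psi(s-s')\qquad\text{if }|s'|\le1 .
\]
The set $\{|\Pi|>1\}$ has measure at most $CK\le L$, so $|\Pi|\le1$ on at least half of $Q_z$. Let $\cO_z$ be the double integral in \eqref{O} restricted to $Q_z\times Q_z$. Then $\int_\R\cO_z\,dz\lesssim\cO$. We average over $x'\in Q_z\cap\{|\Pi|\le1\}$ and use the lower bound on $k$. This yields a number $\Pi_z\in[-1,1]$ with
\[
\int_{Q_z}\Psi(\Pi-\Pi_z)\lesssim\cO_z .
\]
The left-hand side is also $\lesssim1$. Hence $\|\Pi-\Pi_z\|^2_{L^1(Q_z)}\lesssim\cO_z$, and as in \eqref{cell},
\[
|\hat\Pi(z)-\Pi_z|^2+|\hat\Pi_x(z)|^2+|\hat\Pi_{xx}(z)|^2\lesssim\cO_z,\qquad
\int_{Q_z}\Psi(\Pi-\hat\Pi)\lesssim\cO_z+\|\hat\Pi_x\|_{L^2(Q_z)}^2 .
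\]
Since $\Pi-\hat\Pi=P(\rho)-P(\hat\rho)$, integration in $z$ and \eqref{e1} give the second estimate in \eqref{p2}.

The pointwise bound in \eqref{p3} is clear where $\rho\ge r/2$. Elsewhere it follows from $\eta_1\ge c$ and $|w_1|\le1+|\tilde w|$. Next,
\[
\int\rho|\tilde w|^2\le C\|\tilde w\|_2^2+\|\rho_*\|_{3/2}\|\tilde w\|_6^2\lesssim D,
\]
so $\int\hat\eta\lesssim\cN$. Finally, $\hat\Pi^2=\Psi(\hat\Pi)\le CG(\rho,r)+CG(\rho,\hat\rho)$. Therefore $a^2\le C(\eta_1+\hat\eta+|\tilde w|^2)$, and $\int\zeta a^2\lesssim\cN$ because $\zeta\le C$. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{P2}.}
Put $\cH=\cN_0+\alpha+\ep\cO$, and define $q$ by $\frac1q=\frac23-\frac1{\gamma_0}$. Then $6\le q<\infty$, since $\gamma>\frac32$.

\emph{Step 1. Bounds for the test function.} Let $\hat b=\arctan\hat\Pi$. Then $\Phi=\nabla\cA(b-\hat b)+\cA\nabla\hat b$ and $|b-\hat b|^2\le C\Psi(\Pi-\hat\Pi)$. By Lemma \ref{op} and \eqref{p2},
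\begin{equation}\label{Phi}
\|\Phi\|_{H^1}\lesssim\cO^{1/2},\qquad\|\Phi\|_\infty+\|\Phi\|_{W^{1,p}}\lesssim1\quad(2\le p\le q).
\end{equation}
From \eqref{e1}, \eqref{p2}, $\cO\lesssim1$ and Lemma \ref{inter}, we also have
\begin{equation}\label{rs}
\|\rho_*\|_p\lesssim\cO^{1/2}\quad(1\le p\le\gamma_0),\qquad\|(F_1,F_2)\|_{L^2\cap L^\infty}^2\le C\cH .
\end{equation}

The renormalized continuity equation and \eqref{res} give
\begin{equation}\label{beq}
b_t+\dv(bu)-b\dv u=g:=-\frac{\gamma P(\rho)\dv w+\gamma\Pi v_x+P'(r)(F_1+w_1r_x)}{1+\Pi^2}.
\end{equation}
To justify this, replace $\rho$ by a smooth bounded truncation, apply the DiPerna--Lions chain rule \cite{DL}, and remove the truncation by dominated convergence. This is possible because $b$, $\rho\,\partial_\rho b$ and $\partial_rb$ are bounded. The same argument applies to $b^2$. By \eqref{p3},
\[
g^2\le C\big(|\nabla w|^2+F_1^2+\zeta\eta_1+|\tilde w|^2\big),\qquad\text{so that}\qquad\|g\|_2^2\lesssim\cH .
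\]

\emph{Step 2. The material derivative of $\Phi$.} Since $\hat u$ is planar and $\Phi$ is a gradient,
\begin{gather*}
(L^{-2}-\Delta)(\hat u\cdot\Phi)=\hat u\cdot\nabla b-2\hat u_x\cdot\partial_1\Phi-\hat u_{xx}\cdot\Phi,\\
\nabla(\hat u\cdot\Phi)=(\hat u\cdot\nabla)\Phi+(\hat u_x\cdot\Phi)e_1 .
\end{gather*}
We apply $\nabla\cA$ to \eqref{beq} and write $u=\hat u+\tilde w$. The two identities give
\begin{equation}\label{mat}
\Phi_t+(u\cdot\nabla)\Phi=(\tilde w\cdot\nabla)\Phi-(\hat u_x\cdot\Phi)e_1+\nabla\varphi,
\end{equation}
where
\[
\varphi=\cA\big(g+b\dv\tilde w-\dv(b\tilde w)-2\hat u_x\cdot\partial_1\Phi-\hat u_{xx}\cdot\Phi\big).
\]
Only derivatives of $\hat u$ occur on the right of \eqref{mat}. By \eqref{i2}, \eqref{p2}, \eqref{Phi} and $\cO\lesssim1$,
\[
\|\hat u_x\|_{W^{1,\infty}}^2\|\Phi\|_{H^1}^2\lesssim(\ep+\alpha+D)\cO\lesssim\cH .
\]
Also $\|b\tilde w\|_{L^2\cap L^6}\lesssim D^{1/2}$. Hence Lemma \ref{op} gives
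\begin{equation}\label{vphi}
\|\varphi\|_{H^1}+\|\nabla\varphi\|_6\lesssim\cH^{1/2}.
\end{equation}

\emph{Step 3. Testing the momentum equation.} By \eqref{ns} and \eqref{res},
\begin{gather*}
(\rho w)_t+\sum_j\partial_j(\rho u_jw)+\nabla\Pi-\cL w=\mathcal Re_1,\\
\mathcal R=-\rho F_2-\rho w_1v_x+\frac{\rho-r}r\big(P(r)_x-\nu v_{xx}\big).
\end{gather*}
We test this equation with a spatial mollification of $\Phi$ and remove the mollification. The limit is justified by the following pairs of bounds, where $q'$ is the exponent conjugate to $q$:
\begin{align*}
\rho w&\in L^\infty_t(L^2+L^{6/5}),&\Phi_t&\in L^2_t(L^2\cap L^6),\\
\rho u\otimes w&\in L^1_t(L^2+L^{q'}),&\nabla\Phi&\in L^\infty_t(L^2\cap L^q),\\
\Pi&\in L^\infty_t(L^2+L^1),&\dv\Phi&\in L^\infty_t(L^2\cap L^\infty).
\end{align*}
The corrector $I=\int\rho w\cdot\Phi$ satisfies $|I|\lesssim1$. By \eqref{O} and \eqref{mat},
\begin{align*}
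\cO+I'={}&\int\rho w\cdot\big((\tilde w\cdot\nabla)\Phi-(\hat w_x\cdot\Phi)e_1\big)+\int\rho w\cdot\nabla\varphi\\
&-\int\big(\mu\nabla w:\nabla\Phi+(\mu+\lambda)\dv w\dv\Phi\big)+\int(\mathcal R-\rho w_1v_x)\Phi_1\\
=:{}&I_1+I_2+I_3+I_4 .
\end{align*}

For $I_1$, let $(f,Z)$ be $(\tilde w,\nabla\Phi)$ or $(\hat w_x,\Phi)$. In both cases $\|f\|_{H^1}\lesssim D^{1/2}$. Since $\rho|w|\le C(1+\rho_*)(1+|\tilde w|)$, the bounds \eqref{Phi} and \eqref{rs} give
\begin{align*}
\int\rho|w||f||Z|&\le C\big(\|f\|_2+\|\tilde w\|_4\|f\|_4\big)\|Z\|_2\\
&\quad+C\|f\|_6\big(\|\rho_*\|_{3/2}\|Z\|_6+\|\rho_*\|_{\gamma_0}\|\tilde w\|_6\|Z\|_q\big)\lesssim D^{1/2}\cO^{1/2}+D .
\end{align*}

For $I_2$, we write
\[
I_2=-\int(\hat\rho\hat w_1)_x\,\varphi+\int(\rho w-\hat\rho\hat w)\cdot\nabla\varphi .
\]
Here
\begin{gather*}
|(\hat\rho\hat w_1)_x|\le C\big(|\hat w_x|+|\hat\Pi_x|+\zeta a\big),\\
|\rho w-\hat\rho\hat w|\le C\big(|\tilde w|+G(\rho,\hat\rho)^{1/2}\big)+\rho_*(1+|\tilde w|).
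\end{gather*}
The term containing $\rho_*$ is $\lesssim\cN^{1/2}$ in $L^{6/5}$, and all the others are $\lesssim\cN^{1/2}$ in $L^2$. By \eqref{vphi}, $|I_2|\lesssim\cN^{1/2}\cH^{1/2}$.

By \eqref{Phi}, $|I_3|\lesssim D^{1/2}\cO^{1/2}$. Finally, \eqref{e2} and \eqref{i1} give
\[
|\mathcal R-\rho w_1v_x|\le C(1+\rho_*)|F_2|+C(\zeta+\fe)(\eta_1^{1/2}+\eta_1).
\]
Since $\int(\zeta+\fe)\eta_1\lesssim\cH$, it follows from \eqref{Phi} and \eqref{rs} that
\[
|I_4|\lesssim\cH^{1/2}\|\Phi\|_2+\big(\cH^{1/2}\|\rho_*\|_1+\cH\big)\|\Phi\|_\infty\lesssim\cH^{1/2}\cO^{1/2}+\cH .
\]

As $\cN\le\cH+\cO$, these estimates and Young's inequality give
\[
\tfrac12\cO+I'\le K^C(\cN_0+\alpha+\ep\cO).
\]
For large $N_0$ the last term is absorbed. Integration in time finishes the proof. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{P3}.}
\emph{Step 1. The averaged equations.} Let $\ff(\rho,m)=(m,m^2/\rho+P(\rho))$ be the Euler flux, and put
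\[
\bU=(\rho,\rho u_1),\quad\hat\bU=(\hat\rho,\hat\rho\hat u_1),\quad\bW=(r,rv),\quad\bh=[\bU-\bW],\quad\hat\bh=\hat\bU-\bW .
\]
By \eqref{avg}, $\|\bh\|_\infty\le C\delta$ and $\|\bh\|_2^2\le CE$. With $\bF=(F_1,vF_1+rF_2)$, we have
\[
\bW_t+\ff(\bW)_x=\bF+(0,\nu v_{xx}).
\]
Averaging \eqref{ns}, we obtain
\begin{equation}\label{heq}
\bh_t+\big(\ff(\bW+\bh)-\ff(\bW)\big)_x=(0,\tau_x)-[\bF],
\end{equation}
where
\[
(0,\tau)=\ff(\bW+\bh)-\ff(\bW)-[\ff(\bU)-\ff(\bW)]+(0,\nu[w_1]_x).
\]
We claim that
\begin{equation}\label{tau}
\|\bh-\hat\bh\|_2^2+\|\bh_x\|_2^2+\|\tau\|_2^2+\int\zeta|\bh|^2\lesssim\cN .
\end{equation}

Indeed, $\bU-\hat\bU$ and $\ff(\bU)-\ff(\hat\bU)$ are bounded by $C(\hat\eta^{1/2}+\hat\eta)$, and $\int\hat\eta\lesssim\min\{1,\cN\}$. By Young's convolution inequality, their averages are $\lesssim\cN^{1/2}$ in $H^1(\R)$. On the other hand, $\hat\bh$ and $\ff(\hat\bU)-\ff(\bW)$ are smooth functions of $(r,v,\hat\Pi,\hat w_1)$ that vanish when $\hat\Pi=\hat w_1=0$. Their derivatives are therefore bounded by $C(|\hat\Pi_x|+|\hat w_x|+\zeta a)$, which is $\lesssim\cN^{1/2}$ in $L^2$. For planar $f$ we have $\|f-[f]\|_2\le L\|f_x\|_2$. These facts bound the first two terms of \eqref{tau}, and also show that
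\[
\big\|[\ff(\bU)-\ff(\bW)]-\big(\ff(\hat\bU)-\ff(\bW)\big)\big\|_2^2\lesssim\cN .
\]
The other two terms are then bounded using $|\ff(\bW+\bh)-\ff(\hat\bU)|\le C|\bh-\hat\bh|$ and $|\hat\bh|\le Ca$.

\emph{Step 2. The weighted energy of the averaged flow.} Write $\bW+\bh=(R,R(v+\mathsf w))$, and set
\[
\mathsf e=\tfrac12R\mathsf w^2+G(R,r),\qquad\mathsf q=(v+\mathsf w)\mathsf e+(P(R)-P(r))\mathsf w .
\]
Let $\Sigma(\rho,m)=m^2/(2\rho)+H(\rho)$ and $\mathbf d=\nabla\Sigma(\bW+\bh)-\nabla\Sigma(\bW)$. The second component of $\mathbf d$ is $\mathsf w$. The function $\bh$ is smooth in $x_1$ and absolutely continuous in $t$, and $R\ge c$. So the classical relative entropy identity \cite{Da} applies to \eqref{heq}:
\begin{align*}
\mathsf e_t+\mathsf q_x=\mathsf w\tau_x&-v_x\big(R\mathsf w^2+(\gamma-1)G(R,r)\big)-\mathbf d\cdot[\bF]\\
&+\big(\mathbf d-\nabla^2\Sigma(\bW)\bh\big)\cdot\big(\bF+(0,\nu v_{xx})\big).
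\end{align*}
For $j\in\cS$ we have $[\zeta_j]\le C\zeta_j$, by \eqref{s1} and $\ep L\le1$. Hence the terms after $\mathsf w\tau_x$ are bounded by
\[
C(\zeta+\fe)|\bh|^2+C|\bh|\Big([\fe]+\sum_{j\in\cS}|\dot X_j|\zeta_j\Big),
\]
whose integral is $\lesssim\cN+\alpha$.

We multiply the identity by the weight $v_i^--v_i\in(0,\ep_i)$. Its derivatives in $x_1$ and $t$ are $\zeta_i$ and $-(\sigma_i+\dot X_i)\zeta_i$. Since $|\mathsf w_x|\le C(|\bh_x|+\zeta|\bh|)$ and $\zeta_i\le C\ep_i\zeta_i^{1/2}$, integration by parts and \eqref{tau} give
\[
\Big|\int(v_i^--v_i)\mathsf w\tau_x\Big|\le\big(\ep_i\|\mathsf w_x\|_2+\|\zeta_i\mathsf w\|_2\big)\|\tau\|_2\lesssim\ep\cN .
\]
As $\int\mathsf e\lesssim1$, we conclude that
\begin{equation}\label{flux}
\Big|\int_0^t\!\!\int\zeta_i\big(\mathsf q-(\sigma_i+\dot X_i)\mathsf e\big)\Big|\lesssim\ep\Big(1+\int_0^t\cN\Big).
\end{equation}

\emph{Step 3. Taylor expansion in the shock layer.} Set
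\[
\phi=\frac{\kappa_i\hat\Pi}{\rho_mc_m},\qquad\mathcal T=\int\zeta_i(\hat w_1+\phi)^2,\qquad\cZ=\delta\int\zeta_ia^2+\alpha E+K^C\ep\cN,
\]
with a sufficiently large exponent $C$. We claim that
\begin{gather}
\Big|\int\zeta_i\big(\mathsf q-(\sigma_i+\dot X_i)\mathsf e\big)-\frac{\kappa_i\rho_mc_m}2\,\mathcal T\Big|\le C\cZ,\label{t1}\\
\Big|B_i-\rho_m\int\zeta_i\Big(\hat w_1^2+\frac{\gamma-1}2\phi^2\Big)\Big|\le C\cZ,\label{t2}\\
\frac1{\ep_i}\Big|Y_i+\rho_m\int\zeta_i(\hat w_1-\phi)\Big|^2\le C\cZ.\label{t3}
\end{gather}

We first replace $(R,\mathsf w)$ and $(\rho,w_1)$ by $(\hat\rho,\hat w_1)$. In \eqref{t1}, this changes the integrand by at most $C\zeta_i(\delta a^2+\delta^{-1}|\bh-\hat\bh|^2)$. For \eqref{t2}, we use
\begin{align*}
\rho w_1^2-\hat\rho\hat w_1^2&=\rho\tilde w_1^2+2\rho\tilde w_1\hat w_1+(\rho-\hat\rho)\hat w_1^2,\\
G(\rho,r)-G(\hat\rho,r)&=G(\rho,\hat\rho)+(H'(\hat\rho)-H'(r))(\rho-\hat\rho).
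\end{align*}
By \eqref{e2}, the integrand changes by at most $C\zeta_i(\delta a^2+\delta^{-1}\hat\eta)$. The change of $Y_i$ is at most
\[
C\int\zeta_i(\hat\eta^{1/2}+\hat\eta)\lesssim\ep_i^{3/2}\cN^{1/2}.
\]
All these errors are admissible, because of \eqref{p3}, \eqref{tau} and $\zeta_i\le C\ep_i^2$.

We then freeze the coefficients at $U_m$. Put $\theta=\delta+d_{3-i}$. Then $|(r,v)-U_m|+a+|\dot X_i|\le C\theta$, and
\begin{gather*}
\hat\rho-r=\frac{\kappa_i\rho_m}{c_m}\phi+O(\theta a),\qquad G(\hat\rho,r)=\frac{\rho_m}2\phi^2+O(\theta a^2),\qquad H''(r)=\frac{c_m^2}{\rho_m}+O(\theta),\\
v+\hat w_1-\sigma_i-\dot X_i=\kappa_ic_m+O(\theta).
\end{gather*}
Together with \eqref{s2}, these expansions give the main terms in \eqref{t1}--\eqref{t3}. For the remainders, \eqref{i2} and \eqref{p1} give
\[
\int\zeta_i\theta a^2\le\delta\int\zeta_ia^2+\int\fe a^2\le C\cZ .
\]
In \eqref{t3} we also use $\ep_i^{-1}(\int\zeta_i\theta a)^2\le\int\zeta_i\theta^2a^2$ and $\theta\le C$. The claim is proved.

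\emph{Step 4. Conclusion.} On $\cI_i$, the variable $y=y_i$ ranges over an interval of length at least $\frac12$, and $\zeta_i\,dx_1=\ep_i\,dy$. Lemma \ref{poin} and \eqref{s1} give
\[
k_m\int_{\cI_i}\zeta_i\langle w_1\rangle^2\le\frac{1+C\ep}2D_i+\frac{2k_m}{\ep_i}\Big(\int_{\cI_i}\zeta_i\langle w_1\rangle\Big)^2 .
\]
We may pass from $\langle w_1\rangle$ to $\hat w_1$, and from $\cI_i$ to $\R$, since
\[
\int\zeta_i|\langle w_1\rangle-\hat w_1|^2+\int_{\R\setminus\cI_i}\zeta_ia^2\le C\ep^2\|\tilde w\|_2^2+\int\fe a^2\le C\cZ .
\]
Using $2\hat w_1=(\hat w_1-\phi)+(\hat w_1+\phi)$, \eqref{t3} and Young's inequality, we find
\begin{equation}\label{t4}
\mathcal P:=k_m\int\zeta_i\hat w_1^2\le\frac35D_i+C\Big(\frac{Y_i^2}{\ep_i}+\mathcal T+\cZ\Big).
\end{equation}
Since $k_m=\rho_m(1+\frac{\gamma-1}2)$, \eqref{t2} and Young's inequality also give
\begin{equation}\label{t5}
B_i\le\frac{21}{20}\mathcal P+C(\mathcal T+\cZ),\qquad\int\zeta_ia^2\le C(\mathcal P+\mathcal T).
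\end{equation}

Let $\Xi=\int_0^t\alpha E+K^C\ep(1+\int_0^t\cN)$. By \eqref{flux}, \eqref{t1} and \eqref{t5},
\[
\int_0^t(\mathcal T+\cZ)\le C\delta\int_0^t(\mathcal P+\mathcal T)+C\Xi .
\]
For small $\delta$, the term with $\mathcal T$ on the right is absorbed. We insert the result into \eqref{t4} and \eqref{t5} to get
\[
\int_0^tB_i\le\Big(\frac{63}{100}+C\delta\Big)\int_0^tD_i+\frac C{\ep_i}\int_0^tY_i^2+C\Xi .
\]
For large $K_0$ we have $\frac{63}{100}+C\delta\le\frac23$, and the proposition follows. \qed

\section{Further discussion on the existence of weak solutions}

The usual existence theorems do not cover different states at the two ends of $\Omega$. In this section we reduce Lemma \ref{exist} to the following two results of the Lions--Feireisl theory.

\begin{lemma}[\cite{L,FNP,Fe,NS}]\label{LF}
Let $\gamma>\frac32$.

{\rm(i)} On a flat three-dimensional torus, all data of finite energy give a global renormalized weak solution of \eqref{ns}, which satisfies the energy inequality from the initial time.

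{\rm(ii)} Suppose that, on each bounded part of $[0,\infty)\times\Omega$ and for large $n$, the pairs $(\rho_n,u_n)$ are restrictions of such solutions, with the same initial data. Suppose that $\rho_n|u_n|^2+\rho_n^\gamma$ is locally bounded in $L^\infty_tL^1_x$, and $u_n$ in $L^2_tH^1_x$. Then $\rho_n$ is locally bounded in $L^{\gamma+\vartheta}_{t,x}$ for some $\vartheta>0$. Along a subsequence, $\rho_n$, $u_n$, $\rho_nu_n$, $\rho_nu_n\otimes u_n$ converge weakly to $\rho$, $u$, $\rho u$, $\rho u\otimes u$, and the convergence of $\rho_n$ and $\rho_nu_n$ is locally uniform in time. The limit satisfies the renormalized continuity equation. Moreover, if $\overline{\rho\log\rho}$ is the weak limit of $\rho_n\log\rho_n$, then $\mathsf d=\overline{\rho\log\rho}-\rho\log\rho\ge0$ satisfies
\begin{equation}\label{defect}
\mathsf d_t+\dv(\mathsf du)\le0,\qquad\mathsf d|_{t=0}=0 .
\end{equation}
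\end{lemma}

\noindent{\bf Proof of Lemma \ref{exist}.}
We identify $(\R/4n\mathbb Z)\times\T^2$ with $[-n,3n)\times\T^2$, and define a smooth periodic comparison flow by
\[
(\bar r_n,\bar v_n)(x_1)=
\begin{cases}
(\bar r,\bar v)(x_1),&-n\le x_1\le n,\\
(\bar r,\bar v)(2-x_1/n),&n\le x_1\le3n .
\end{cases}
\]
Let $(\rho_n,u_n)$ be the solution from Lemma \ref{LF}(i) whose data are $(\rho_0,m_0)$ for $|x_1|<n$ and $(\bar r_n,\bar r_n\bar v_ne_1)$ elsewhere. It satisfies \eqref{rei} on the torus, with $s=0$, relative to $(\bar r_n,\bar v_ne_1)$. Denote the corresponding quantities by $w_n,\eta_n,E_n,D_n$. Then $E_n(0)$ is at most the energy $E(0)$ of the original data relative to $(\bar r,\bar ve_1)$.

The integrand on the right of \eqref{rei} is bounded by
\[
C\big(\mathbf 1_{[-1,1]}+n^{-1}\mathbf 1_{[n,3n]}\big)(\eta_n^{1/2}+\eta_n)+C\big(\mathbf 1_{[-1,1]}+n^{-2}\mathbf 1_{[n,3n]}\big)|\rho_n-\bar r_n||w_n| .
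\]
The proof of Lemma \ref{vac} works on the torus as long as $1+E_n\le cn$. In that range the integral of the last expression is at most $\frac12D_n+C(1+E_n)$. Gronwall's inequality and a continuity argument show that, for every $T$ and all large $n$,
\[
\operatorname*{ess\,sup}_{(0,T)}E_n+\int_0^T\|w_n\|_{H^1}^2\,dt\le C(T,E_0).
\]
It follows that the region $n\le x_1\le3n$ contributes $O(n^{-1/2})$ to \eqref{rei}.

We now apply Lemma \ref{LF}(ii). The nonnegative functions $\rho_n\log(\rho_n/\bar r_n)-\rho_n+\bar r_n$ are bounded in $L^\infty(0,T;L^1\cap L^{6/5})$, and their weak limit dominates $\mathsf d$. Hence $\mathsf d$ and $\mathsf du$ are integrable on $(0,T)\times\Omega$. Integrating \eqref{defect} over $\Omega$ gives $\mathsf d=0$. Thus $\rho_n\to\rho$ strongly in $L^\gamma_{\rm loc}([0,\infty)\times\Omega)$, and $(\rho,u)$ is a renormalized solution of \eqref{ns} with the required time continuity and initial values.

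Finally, we pass to the limit in \eqref{rei}. The left-hand side is weakly lower semicontinuous, the terms supported in $|x_1|\le1$ converge, and the remaining terms tend to zero. So $(\rho,u)$ satisfies Definition \ref{def}. \qed

\end{document}
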